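\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\les}{\lesssim}
\newcommand{\norm}[1]{\Vert #1\Vert}

\title[Soliton resolution for the equivariant Faddeev model]{Soliton resolution for the equivariant Faddeev model in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equivariant Faddeev equation in $2+1$ dimensions, for data of any size and any degree. Every finite energy solution is shown to be global. As $t\to\pm\infty$, it decouples into a free wave and finitely many harmonic maps, which spread to infinity at separated sublinear rates.
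\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Faddeev model \cite{Fa76} describes maps from Minkowski space into $\mathbb{S}^2$. Its Lagrangian is that of wave maps plus a term quartic in the derivatives. In $2+1$ dimensions, for equivariant maps $(\sin u\cos\theta,\sin u\sin\theta,\cos u)$ with $u=u(t,r)$, the field equation is
\begin{equation}\label{fad}
\Big(1+\frac{\sin^2u}{r^2}\Big)(u_{tt}-u_{rr})-\Big(1-\frac{\sin^2u}{r^2}\Big)\frac{u_r}{r}+\frac{\sin 2u}{2r^2}\big(1+u_t^2-u_r^2\big)=0,
\end{equation}
with initial data
\begin{equation}\label{data}
u(0,r)=u_0(r),\qquad u_t(0,r)=u_1(r).
\end{equation}
The associated energy is
\[
E(u)=\frac12\int_0^\infty\Big[\Big(1+\frac{\sin^2u}{r^2}\Big)(u_t^2+u_r^2)+\frac{\sin^2u}{r^2}\Big]\,r\,dr .
\]
When it is finite, $u_0$ has limits in $\pi\Z$ at $r=0$ and $r=\infty$. For $n\in\Z$, let $\mathcal E_n$ be the set of finite energy pairs $(u_0,u_1)\in H^1_{\rm loc}\times L^2_{\rm loc}$ with $u_0(0)=0$ and $u_0(\infty)=n\pi$. We call $n$ the degree.

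Equation \eqref{fad} is not scale invariant: replacing $u$ by $u(\mu t,\mu r)$ multiplies the quartic term by $\mu^{-2}$. Large scales are therefore governed by the co-rotational wave map equation
\begin{equation}\label{wm}
u_{tt}-u_{rr}-\frac{u_r}{r}+\frac{\sin 2u}{2r^2}=0 .
\end{equation}
Its nonconstant stationary solutions of finite energy are the harmonic maps $m\pi\pm Q(r/\lambda)$, where
\[
Q(r)=2\arctan r,
\]
and each has energy $2$. Equation \eqref{fad} itself has no such solution. Hence a solution of nonzero degree can neither scatter nor settle down to an equilibrium. Our main result describes what it does instead.

Write $L^2=L^2((0,\infty),r\,dr)$, and let $H$ be the space with norm $\norm{f}_H^2=\norm{f_r}_{L^2}^2+\norm{f/r}_{L^2}^2$. A \emph{free wave} is a solution of
\[
\Box u_L:=\big(\partial_t^2-\partial_r^2-r^{-1}\partial_r+r^{-2}\big)u_L=0
\]
with data in $H\times L^2$. Its energy is $E_L(u_L)=\frac12\norm{u_L}_H^2+\frac12\norm{\partial_tu_L}_{L^2}^2$. Equivalently, $u_L/r$ is a radial finite energy solution of the linear wave equation in dimension four.

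\begin{Theorem}\label{main}
Let $n\in\Z$ and $(u_0,u_1)\in\mathcal E_n$. Then \eqref{fad}--\eqref{data} has a unique global finite energy solution $u$. There exist a free wave $u_L$, an integer $N\ge0$, signs $\iota_1,\dots,\iota_N\in\{\pm1\}$ with sum $n$, and positive continuous functions $\lambda_1,\dots,\lambda_N$, defined for large $t$, such that
\begin{equation}\label{res}
\lim_{t\to\infty}\Big(\Big\Vert u(t)-\sum_{j=1}^N\iota_jQ\Big(\frac{\cdot}{\lambda_j(t)}\Big)-u_L(t)\Big\Vert_H+\norm{\partial_tu(t)-\partial_tu_L(t)}_{L^2}\Big)=0
\end{equation}
and, if $N\geq1$,
\begin{equation}\label{scales}
\lim_{t\to\infty}\Big(\frac1{\lambda_1(t)}+\sum_{j=1}^{N-1}\frac{\lambda_j(t)}{\lambda_{j+1}(t)}+\frac{\lambda_N(t)}{t}\Big)=0 .
\end{equation}
Moreover,
\begin{equation}\label{quartic}
\lim_{t\to\infty}\int_0^\infty\frac{\sin^2u}{r^2}(u_t^2+u_r^2)\,r\,dr=0\qquad\text{and}\qquad E(u)=2N+E_L(u_L).
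\end{equation}
\end{Theorem}

Finite energy solutions are defined in Section~\ref{sec:cauchy}. By time reversal, a decomposition of the same form holds as $t\to-\infty$. At low energy, the degree determines the number of bubbles and their signs.

\begin{Corollary}\label{cor}
The condition $E<2|n|+4$ defines a nonempty open subset of $\mathcal E_n$. For data in this set, $N=|n|$ and every $\iota_j$ has the sign of $n$. In particular, solutions of degree zero with $E<4$ scatter, and towers of any number of bubbles of equal sign arise from open sets of data.
\end{Corollary}

Global existence for the Faddeev model with small data was proved by Lei, Lin, and Zhou \cite{LLZ11}. In the equivariant class, Geba, Nakanishi, and Zhang \cite{GNZ15} obtained scattering for data that are small in a critical Besov space. Creek \cite{Cr14} and Geba and Grillakis \cite{GG19} showed that large, sufficiently smooth data for \eqref{fad} produce global solutions. They adapted a change of unknown that Li \cite{Li21} introduced for the Skyrme model in $3+1$ dimensions. We are not aware of any earlier description of large solutions of \eqref{fad} as $t\to\infty$, in any degree.

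For the Skyrme model in $3+1$ dimensions, the numerical study of Bizo\'n, Chmaj, and Rostworowski \cite{BCR07} indicated that every solution relaxes to the static solution of its degree. Lawrie and Rodriguez \cite{LR19} proved a conditional result of this kind for a semilinear version of that model. Stable soliton resolution for the corotational Skyrme model is the subject of a recent preprint of Jeong \cite{Je26}. These problems reduce to radial wave equations in dimension five and have no bubbles at large scales. Equation \eqref{fad} reduces to dimension four, where half of the exterior energy estimate fails \cite{CKS14}, and it is energy-critical at large scales.

For wave maps \eqref{wm}, a decomposition along a sequence of times was obtained by C\^ote, Kenig, Lawrie, and Schlag \cite{CKLS15}, C\^ote \cite{Co15}, and Jia and Kenig \cite{JK17}. Duyckaerts, Kenig, Martel, and Merle \cite{DKMM22} proved it for all times, and Jendrej and Lawrie \cite{JL25} treated every equivariance class. Theorem~\ref{main} does not follow from these results, since the quartic term is not a perturbation at scales $r\les1$. Indeed, it removes the finite time blow-up that \eqref{wm} exhibits \cite{KST08,RR12}. We leave open the growth rates of the $\lambda_j$, the sign patterns that occur at higher energy, and the higher equivariance classes.

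\subsection{Outline of the proof of Theorem~\ref{main}}

The central idea comes from the work of Camliyurt and Kenig \cite{CK25} on supercritical waves in dimension four, whose rigidity argument follows \cite{DKMM22}. In that dimension, the channels of energy estimate is available only for data of the form $(v_0,0)$. Two devices compensate for this in \cite{CK25}. One applies the estimate to the even part of the solution about every time $t_0$, and closes by a supremum over $t_0$. The other reaches the velocity by differentiating the solution in time.

We use both devices at once, on the difference $U(t+\tau)-U(t)$ of a non-radiative solution $U$. This gives the rigidity result, Proposition~\ref{rigid}, without separating constant sign solutions from odd ones. It rests on two a priori bounds, proved in Section~\ref{sec:decay}:
\[
|W_\pm(t,r)-G_\pm(r\pm t)|\les r^{-1/2},
\qquad
\sum_{i\in\Z}\ \sup_{r\sim 2^i,\ |t-t_0|\le r}\sin^2u(t,r)\les E(u).
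\]
Here $W_\pm$ are weighted null derivatives of $u$ and $G_\pm$ are their radiation fields. The first bound comes from integration along null rays, a technique going back to Christodoulou and Tahvildar-Zadeh \cite{CTZ93} and Shatah and Tahvildar-Zadeh \cite{STZ92}. It forces every rescaled limit of $u$ to satisfy $|\nabla_{t,r}U|\les1/r$. The second makes the potential of the linearized equation summable over dyadic scales outside a light cone.

Section~\ref{sec:cauchy} solves the Cauchy problem in the energy space, and Section~\ref{sec:prelim} collects the tools for the rigidity method. In Section~\ref{sec:compact} we deduce Theorem~\ref{main} from Proposition~\ref{rigid}. Rigidity first gives a decomposition of $u(t)$ in $L^\infty$, which the estimate for even data then upgrades to $H$. As in \cite{DKMM22}, this step says nothing about the velocity. However, it confines the excess kinetic energy asymptotically to a discrete set, and a virial identity selects the value zero. Proposition~\ref{rigid} is proved in Section~\ref{sec:rigid}.

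\section{The Cauchy problem in the energy space}\label{sec:cauchy}

A subscript such as in $H_{>R}$ or $L^2_{<R}$ restricts a norm to $r>R$ or $r<R$. We often use $|f(R)|\le\norm{f}_{H_{>R}}$. For a space-time region $\Omega$, we write $\norm{f}_{L^1L^2(\Omega)}=\int_\R\norm{(\mathbf 1_\Omega f)(t)}_{L^2}\,dt$.

\subsection{A semilinear form of the equation}

To accommodate rescalings, we introduce a parameter $\varepsilon\ge0$ and set
\[
a(r,y)=\Big(1+\frac{\varepsilon^2\sin^2y}{r^2}\Big)^{1/2},\qquad A(r,y)=ra^2,\qquad V(r,y)=\frac{\sin^2y}{2r}.
\]
The Euler--Lagrange equation of $\frac12A(u_t^2-u_r^2)-V$ is
\begin{equation}\label{EL}
A(u_{tt}-u_{rr})-A_ru_r+\tfrac12A_y(u_t^2-u_r^2)+V_y=0,
\end{equation}
where $A$, $V$, and their partial derivatives are evaluated at $(r,u)$. This is \eqref{fad} for $\varepsilon=1$ and \eqref{wm} for $\varepsilon=0$. If $u$ solves \eqref{fad}, then $u(\mu t,\mu r)$ solves \eqref{EL} with $\varepsilon=1/\mu$ and has the same energy.

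Following \cite{Li21,Cr14,GG19}, we use the unknown $\Phi=\varphi(r,u)$, where
\[
\varphi(r,y)=\int_0^ya(r,z)\,dz,\qquad\text{and we put}\qquad F_\varepsilon(r,y)=\int_0^y\sin^2z\,\frac{1+a(r,z)^2}{a(r,z)^3}\,dz .
\]
Note that $F_0(y)=y-\frac12\sin2y$. Direct differentiation gives
\[
r\partial_ra=a^{-1}-a,\qquad(r\partial_r)^2a=a-a^{-3},\qquad\partial_y\Big(\frac{\sin y\cos y}{a}\Big)=a^{-3}-\sin^2y\,\frac{1+a^2}{a^3}.
\]
By the chain rule, \eqref{EL} is equivalent to
\[
\Phi_{tt}-\Phi_{rr}-\frac{\Phi_r}{r}=-\frac1{r^2}\Big(\frac{\sin u\cos u}{a}+\big((r\partial_r)^2\varphi\big)(r,u)\Big).
\]
The expression in parentheses equals $\varphi-F_\varepsilon$, so \eqref{EL} becomes
\begin{equation}\label{semi}
\Box\Phi=r^{-2}F_\varepsilon(r,u).
\end{equation}
We record the relations
\begin{equation}\label{dPhi}
\Phi_t=au_t,\qquad\Phi_r+\frac{\Phi}{r}=au_r+\frac1r\int_0^u\frac{dz}{a(r,z)}
\end{equation}
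and the bounds
\begin{equation}\label{lip}
|y-y'|\le|\varphi(r,y)-\varphi(r,y')|,\qquad0\le\partial_yF_\varepsilon\le2\sin^2y .
\end{equation}
If $u$ is bounded, then for $r\ge1$
\begin{equation}\label{far}
|\Phi-u|\les r^{-2},\qquad|\Phi_r-au_r|\les r^{-3},\qquad|a-1|\les r^{-2}.
\end{equation}

Now let $\varepsilon=1$. Fix a smooth function $B(r)$ equal to $0$ for $r\le1$ and to $n\pi$ for $r\ge2$. The map
\begin{equation}\label{chart}
(u_0,u_1)\longmapsto\big(\varphi(r,u_0)-B,\ a(r,u_0)u_1\big)
\end{equation}
is a bijection from $\mathcal E_n$ onto $H\times L^2$. Indeed, let $(u_0,u_1)\in\mathcal E_n$. Near $r=0$ we have $|u_0|\les|\sin u_0|$, so $r^{-1}(r\Phi)_r\in L^2_{<1}$ by \eqref{dPhi}. Since $r\Phi\to0$ at the origin, Hardy's inequality gives $\Phi\in H_{<1}$. Near infinity $|u_0-n\pi|\les|\sin u_0|$, so $\Phi-n\pi\in H_{>1}$ by \eqref{far}. The converse follows from the same formulas and $|u_0|\le|\Phi|$.

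We give $\mathcal E_n$ the topology induced by \eqref{chart}. By \eqref{dPhi} and \eqref{lip}, both $au_r$ and $r^{-1}\sin u$ are Lipschitz functions of $\Phi-B\in H$ with values in $L^2$. In particular, $E$ is continuous on $\mathcal E_n$.

A \emph{finite energy solution} of \eqref{fad} is a function $u$ such that $(\Phi-B,\Phi_t)$ is continuous in time with values in $H\times L^2$, and \eqref{semi} holds with $\varepsilon=1$ in the sense of distributions in $r>0$.

\begin{Proposition}\label{gwp}
Each $(u_0,u_1)\in\mathcal E_n$ generates a unique global finite energy solution. The solution depends continuously on its data, and its energy is conserved.
\end{Proposition}

\begin{proof}
The function $\psi=\Phi-B$ solves $\Box\psi=\mathcal F(r,\psi)$, where $\mathcal F=r^{-2}F_1(r,u)-\Box B$. Since $\sin^2u=r^2(a^2-1)$, we have
\[
0\le\partial_\psi\mathcal F=\frac{\sin^2u}{r^2}\cdot\frac{1+a^2}{a^4}=1-a^{-4}\le\min(1,2r^{-2})\le\frac{\sqrt2}{r}.
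\]
Also, $\mathcal F(r,0)$ vanishes for $r\le1$ and is $O(r^{-4})$ at infinity. Thus $\mathcal F$ is a globally Lipschitz map from $H$ to $L^2$. The free evolution is unitary on $H\times L^2$, and $C_c^\infty(0,\infty)$ is dense in $H$. Picard iteration therefore gives global existence, uniqueness, and Lipschitz dependence on bounded time intervals. Conservation of energy is verified in the next subsection.
\end{proof}

\subsection{Conservation laws}

Define
\[
W_\pm=\sqrt A\,(u_t\pm u_r),\qquad e=\tfrac14(W_+^2+W_-^2)+V,\qquad p=\tfrac14(W_+^2-W_-^2),
\]
so that $E=\int_0^\infty e\,dr$ and $e\pm p=\frac12W_\pm^2+V$. Equation \eqref{EL} takes the form
\begin{equation}\label{null}
(\partial_t\mp\partial_r)W_\pm=\mp\frac{A_r}{2A}W_\mp-\frac{V_y}{\sqrt A}.
\end{equation}
Since $W_\pm=\sqrt r\,(\Phi_t\pm\Phi_r\mp\varphi_r(r,u))$, passing from \eqref{semi} to \eqref{null} requires only the chain rule in $H^1_{\rm loc}$. So \eqref{null} holds for finite energy solutions. Its right side is in $L^2_{\rm loc}$, and we may multiply it by $W_\pm$. This gives, as distributions in $r>0$,
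\begin{gather}
\partial_te-\partial_rp=0,\label{en}\\
\partial_t(rp)-\partial_r\big(r(e-2V)\big)=-ru_t^2-\varepsilon^2\,\frac{\sin^2u}{r}\,u_r^2 .\label{vir}
\end{gather}

To see that no energy is lost at the origin, first take $(\psi,\psi_t)(0)$ in the domain of the generator of the free evolution. Comparing $\psi$ with its time translates shows that $(\psi,\psi_t)$ is locally Lipschitz in time with values in $H\times L^2$. Hence $\Phi_t$ is bounded in $H\subset L^\infty$, locally in time, and
\[
\frac1\delta\int_\delta^{2\delta}|p|\,dr\les\norm{\Phi_t}_{L^\infty}\norm{au_r}_{L^2_{<2\delta}}\longrightarrow0\qquad\text{as }\delta\to0 .
\]
Thus \eqref{en} implies that $E$ is conserved. The general case follows by density.

Because $|p|\le e$, identity \eqref{en} also yields
\begin{equation}\label{fsp}
\int_{\alpha+|t|}^{\beta}e(t_0+t,r)\,dr\le\int_\alpha^{\beta+|t|}e(t_0,r)\,dr\qquad\text{if }\alpha\ge0\text{ and }\alpha+|t|<\beta\le\infty,
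\end{equation}
and, for almost every $x\in\R$, the flux bounds
\begin{equation}\label{flux}
\int_0^\infty(e+p)(r-x,r)\,dr\le E,\qquad\int_0^\infty(e-p)(x-r,r)\,dr\le E .
\end{equation}
Finally, Cauchy--Schwarz gives $\int_0^r|\sin u|\,|u_r|\,d\rho\le\min(E,r\sqrt E)$. Therefore
\begin{equation}\label{sup}
|u(t,r)|\les\min(1,\sqrt r)\qquad\text{for all }t\text{ and }r .
\end{equation}

\section{Decay results for finite energy solutions}\label{sec:decay}

In this section and in Section~\ref{sec:compact}, $u$ is a fixed finite energy solution of \eqref{fad} of degree $n$. Implicit constants may depend on its energy $E$.

\begin{Lemma}\label{ray}
There exist $G_\pm\in L^2(\R)$ such that, for every $t$ and almost every $r>0$,
\begin{equation}\label{rayest}
|W_\pm(t,r)-G_\pm(r\pm t)|\les r^{-1/2}.
\end{equation}
\end{Lemma}

\begin{proof}
We have $|A_r|\le A/r$ and $|V_y|/\sqrt A\le\sqrt{2V}/r$. Hence \eqref{null} gives
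\[
|(\partial_t+\partial_r)W_-|\les r^{-1}(e+p)^{1/2}.
\]
On almost every ray $r-t=x$, Cauchy--Schwarz and \eqref{flux} bound the integral of the right side from $r$ to $\infty$ by $C(E/r)^{1/2}$. Thus $W_-$ has a limit $G_-(x)$ along the ray, and \eqref{rayest} holds for almost every $(t,r)$. Fatou's lemma gives $\norm{G_-}_{L^2(\R)}^2\le4E$. Since $W_-$ is continuous in $t$ with values in $L^2(dr)$, the estimate holds at every time. The proof for $W_+$ uses the rays $r+t=x$.
\end{proof}

For a function $g(t,r)$, a time $t_0$, and $i\in\Z$, define
\[
M_i(g;t_0)=\sup\big\{|g(t,r)|:\ 2^i\le r\le2^{i+1},\ |t-t_0|\le r\big\}.
\]

\begin{Lemma}\label{max}
For every $t_0\in\R$, we have $\sum_{i\in\Z}M_i(\sin u;t_0)^2\les E$.
\end{Lemma}

\begin{proof}
We may assume $t_0=0$ and $0\le t\le r$. Let $w(\rho)=((\rho-t)/r)^{1/2}$ for $r\le\rho\le2r$. Then $w\ge2^{-1/2}$ on $[3r/2,2r]$, and $\int_r^{2r}(\rho w)^{-1}d\rho\le2$. Average the inequality
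\[
|\sin u(t,r)|\le|\sin u(t,\rho)|+\int_r^{2r}|u_r(t,\rho')|\,d\rho'
\]
over $\rho\in[3r/2,2r]$ and apply Cauchy--Schwarz. We obtain
\[
\sin^2u(t,r)\les\int_r^{2r}e(t,\rho)w(\rho)\,d\rho\le r^{-1/2}\int_0^{2r-t}\frac1{2\sqrt x}\int_{t+x}^{2r}e(t,\rho)\,d\rho\,dx .
\]
By \eqref{fsp}, the inner integral is at most $\int_x^{3r}e(0,\rho)\,d\rho$. Hence
\[
\sin^2u(t,r)\les\int_0^{3r}(\rho/r)^{1/2}\,e(0,\rho)\,d\rho .
\]
Summing over dyadic values of $r$ completes the proof.
\end{proof}

We next identify the radiation. We use Friedlander's theory of radiation fields \cite{Fr80}, in the form of \cite[Theorem~2.1]{DKM19}. For radial waves in dimension four, it states that each $G\in L^2(\R)$ determines a unique free wave $u_L$ such that
\begin{equation}\label{fried}
\sqrt r\,(\partial_t-\partial_r)u_L-G(r-t),\qquad\sqrt r\,(\partial_t+\partial_r)u_L,\qquad u_L/\sqrt r
\end{equation}
all tend to zero in $L^2((0,\infty),dr)$ as $t\to+\infty$.

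From now on, $u_L$ is the free wave associated with $G=G_-$, and $E_L=E_L(u_L)$. By \eqref{fried}, both $\norm{\partial_tu_L(t)}_{L^2}^2$ and $\norm{\partial_ru_L(t)}_{L^2}^2$ tend to $E_L$. Moreover, for every $\sigma\in\R$,
\begin{equation}\label{inner}
\lim_{t\to\infty}\Big(\norm{u_L(t)}_{H_{<t-\sigma}}+\norm{\partial_tu_L(t)}_{L^2_{<t-\sigma}}\Big)=\gamma(\sigma):=\norm{G_-}_{L^2(-\infty,-\sigma)},
\end{equation}
and $\gamma(\sigma)\to0$ as $\sigma\to\infty$.

\begin{Lemma}\label{rad}
For $t\in\R$ and $R>0$, let
\[
D(t,R)=\norm{\Phi(t)-n\pi-u_L(t)}_{H_{>R}}+\norm{\Phi_t(t)-\partial_tu_L(t)}_{L^2_{>R}}.
\]
Then
\begin{gather}
\lim_{\rho\to\infty}\ \sup_{t\in\R}D(t,\rho+|t|)=0,\label{ext1}\\
\lim_{t\to+\infty}D(t,t-\sigma)=0\qquad\text{for every }\sigma\in\R .\label{ext2}
\end{gather}
\end{Lemma}

\begin{proof}
By \eqref{fsp}, the energy of $u(t)$ in $r>\rho+|t|$ tends to zero as $\rho\to\infty$, uniformly in $t$. The same is true of $u_L$. This energy bounds $\int_{\rho+|t|}^\infty|\sin u||u_r|\,dr$, so $|u-n\pi|\les|\sin u|$ in that region when $\rho$ is large. Now \eqref{ext1} follows from \eqref{far}.

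In view of \eqref{ext1}, it suffices to prove \eqref{ext2} with the norms restricted to a strip $t-\sigma<r<t+\rho$ of fixed width. There, \eqref{far}, \eqref{sup}, and Lemma~\ref{ray} give
\[
\sqrt r\,(\Phi_t\pm\Phi_r)=G_\pm(r\pm t)+O(t^{-1/2}),\qquad(\Phi-n\pi)/\sqrt r=O(t^{-1/2}).
\]
Since $G_+(\cdot+t)\to0$ in $L^2((0,\infty),dr)$, comparison with \eqref{fried} proves the claim.
\end{proof}

\section{Preliminaries for the rigidity method}\label{sec:prelim}

\subsection{Stationary solutions}

\begin{Lemma}\label{stat}
Let $\varepsilon\ge0$, and let $U(r)$ be a continuous stationary solution of \eqref{semi} on $(0,\infty)$ with finite energy. Then either $U$ is a constant in $\pi\Z$, or $\varepsilon=0$ and $U=m\pi\pm Q(r/\lambda)$ for some $m\in\Z$ and $\lambda>0$.
\end{Lemma}

\begin{proof}
The function $U$ is smooth, since it solves an ordinary differential equation. By \eqref{vir},
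\[
\big(r(e-2V)\big)'=\varepsilon^2r^{-1}\sin^2U\,U_r^2\ge0 .
\]
As $e$ is integrable, the monotone function $r(e-2V)$ tends to zero along a sequence at each end of $(0,\infty)$. It therefore vanishes identically.

If $\varepsilon>0$, then $\cos U$ is constant. So $U$ is constant, and $e=2V$ forces $\sin U=0$. If $\varepsilon=0$, then $r^2U_r^2=\sin^2U$. If both sides vanish at a point, $U$ is constant by uniqueness for the second order equation. Otherwise $rU_r=\pm\sin U$ with a fixed sign, and integration gives the stated formula.
\end{proof}

\subsection{Channels of energy in dimension four}

The following estimate is \cite[Lemma~3.9]{DKMM22}. The case $R=0$ goes back to \cite{CKS14}; see also \cite{LSW24}.

\begin{Lemma}\label{chan0}
Let $v_0\in\dot H^1(\R^4)$ and $g\in L^1((0,\infty),L^2(\R^4))$ be radial, and let $v$ solve $v_{tt}-\Delta v=g$ with data $(v_0,0)$. Set $\pi_0^\perp v_0=v_0$, and $\pi_R^\perp v_0=v_0-R^2v_0(R)|x|^{-2}$ for $R>0$. There is an absolute constant $C$ such that, for all $R\ge0$,
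\[
\norm{\nabla\pi_R^\perp v_0}_{L^2(|x|>R)}\le C\Big(\lim_{t\to\infty}\norm{\nabla v(t)}_{L^2(|x|>R+t)}+\int_0^\infty\norm{g(t)}_{L^2(|x|>R+t)}\,dt\Big).
\]
\end{Lemma}

Let $\Omega(t_0,R)=\{(t,r):r>R+|t-t_0|\}$. We use Lemma~\ref{chan0} in the following form, which places no condition on the size of the velocity.

\begin{Corollary}\label{chan}
Let $\Box h=f$ in $\Omega=\Omega(t_0,R)$, with $(h,h_t)(t_0)\in H_{>R}\times L^2_{>R}$ and $f\in L^1L^2(\Omega)$. Put
\[
\mathcal R=\sum_\pm\limsup_{t\to\pm\infty}\norm{h(t)}_{H_{>R+|t-t_0|}}+\norm{f}_{L^1L^2(\Omega)}.
\]
Then, with absolute constants,
\begin{alignat}{2}
\norm{h(t_0)}_H&\les\mathcal R&\qquad&\text{if }R=0,\label{ch1}\\
|2h(t_0,2R)-h(t_0,R)|&\les\mathcal R&&\text{if }R>0 .\label{ch2}
\end{alignat}
\end{Corollary}

\begin{proof}
Extend the data to $H\times L^2$, and extend $f$ by zero outside $\Omega$. By finite speed of propagation, the resulting solution agrees with $h$ in $\Omega$. Apply Lemma~\ref{chan0} to
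\[
v(t,r)=\frac{h(t_0+t,r)+h(t_0-t,r)}{2r},
\]
which has data $(h(t_0)/r,0)$. For any $z\in H_{>R}$,
\[
\int_R^\infty\big((z/r)_r\big)^2r^3\,dr=\norm{z}_{H_{>R}}^2+z(R)^2,
\]
and the right side is comparable to $\norm{z}^2_{H_{>R}}$. This proves \eqref{ch1}. When $R>0$, it bounds $z=h(t_0,r)-Rh(t_0,R)/r$ in $H_{>R}$. Evaluating $z$ at $r=2R$ gives \eqref{ch2}.
\end{proof}

Source terms will be estimated one dyadic block at a time. The block $\{2^i\le r\le2^{i+1},\ |t-t_0|\le r\}$ has duration $2^{i+2}$, and $\norm{r^{-2}}_{L^2_{>2^i}}\le2^{-i}$. Hence, for $I\in\Z\cup\{-\infty\}$,
\begin{equation}\label{blocks}
\norm{f}_{L^1L^2(\Omega(t_0,0)\cap\{r\ge2^I\})}\les\sum_{i\ge I}M_i(r^2f;t_0).
\end{equation}

\subsection{The rigidity statement}

The next result covers the Faddeev equation and the wave map equation together. For $\varepsilon=0$, it is a variant of the rigidity theorem of \cite{DKMM22}, with stronger hypotheses. No boundary condition is imposed at the origin.

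\begin{Proposition}\label{rigid}
Let $\varepsilon\ge0$. Let $U$ be bounded and locally Lipschitz on $\R\times(0,\infty)$, and suppose that $\varphi(r,U)$ solves \eqref{semi} in the sense of distributions. Assume that
\begin{enumerate}
\item[(i)] the energy of $U(t)$ is essentially bounded in $t$;
\item[(ii)] $a(r,U)\,(|U_t|+|U_r|)\le C/r$ for some constant $C$;
\item[(iii)] $\sum_{i\in\Z}M_i(\sin U;0)^2<\infty$.
\end{enumerate}
Then $U$ does not depend on $t$.
\end{Proposition}

The proof is given in Section~\ref{sec:rigid}. We first show that it implies Theorem~\ref{main}.

\section{Compactness procedure}\label{sec:compact}

\subsection{Rescaled limits}

\begin{Lemma}\label{limit}
Let $t_k\to\infty$ and $\inf_k\mu_k>0$. Along a subsequence, $u_k(t,r)=u(t_k+\mu_kt,\mu_kr)$ converges locally uniformly on $\R\times(0,\infty)$ to a function $U$ independent of $t$. Either $U$ is a constant in $\pi\Z$, or $\mu_k\to\infty$ and $U=m\pi\pm Q(r/\lambda)$.
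\end{Lemma}

\begin{proof}
We may assume that $\varepsilon_k=1/\mu_k\to\varepsilon\ge0$. The function $u_k$ solves the equation with parameter $\varepsilon_k$. It is bounded by \eqref{sup}, and its first derivatives are bounded in $L^\infty_tL^2$. So the $u_k$ are uniformly H\"older continuous on compact sets. Along a subsequence, $u_k\to U$ locally uniformly, and the derivatives converge weakly in $L^2_{\rm loc}$.

We check the hypotheses of Proposition~\ref{rigid}. Equation \eqref{semi} has no derivatives in its nonlinearity, so it passes to the limit. Condition (i) follows from weak lower semicontinuity. Condition (iii) follows from Lemma~\ref{max} and Fatou's lemma, because a rescaled dyadic block is covered by two standard ones.

For (ii), let $W_\pm^k$ be the null derivatives of $u_k$. Rescaling \eqref{rayest} gives
\[
\big|W^k_\pm(t,r)-\sqrt{\mu_k}\,G_\pm\big(\mu_k(r\pm t)\pm t_k\big)\big|\les r^{-1/2}.
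\]
The functions $x\mapsto\sqrt{\mu_k}\,G_\pm(\mu_kx\pm t_k)$ tend weakly to zero in $L^2(\R)$. This holds by concentration if $\mu_k\to\infty$, and by translation if $\mu_k$ has a finite limit. Also, $W_\pm^k$ converges weakly in $L^2_{\rm loc}$ to $\sqrt r\,a(r,U)(U_t\pm U_r)$. The pointwise bound is preserved under weak limits, so (ii) holds.

Proposition~\ref{rigid} and Lemma~\ref{stat} now give the result.
\end{proof}

\begin{Proposition}\label{unif}
Every sequence $t_k\to\infty$ has a subsequence with the following property. There are $N\ge0$, signs $\iota_j$ with sum $n$, and scales $1\ll\lambda_{1,k}\ll\dots\ll\lambda_{N,k}\ll t_k$ such that
\begin{equation}\label{eta}
\eta_k:=\sup_{r>0,\ |t-t_k|\le r}|u(t,r)-\QQ_k(r)|\longrightarrow0,\qquad\text{where}\quad\QQ_k(r)=\sum_{j=1}^N\iota_jQ(r/\lambda_{j,k}).
\end{equation}
\end{Proposition}

\begin{proof}
Call a sequence $\lambda_k\to\infty$ a \emph{bubble} if $u(t_k,\lambda_kr)\to m\pi\pm Q(r)$ locally uniformly, for some $m\in\Z$. Bubbles whose mutual ratios tend to $0$ or $\infty$ carry energy at least $2$ each, on disjoint sets. There are thus at most $E/2$ of them. After extraction, we have a family $\lambda_{1,k}\ll\dots\ll\lambda_{N,k}$, with signs $\iota_j$, that cannot be enlarged along any further subsequence.

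Suppose that $r_k/\lambda_{j,k}$ tends to $0$ or $\infty$ for each $j$. Then $\sin u(t_k,r_k)\to0$. Along subsequences where $r_k\to0$, this follows from \eqref{sup}. Along the others, it follows from Lemma~\ref{limit} with $\mu_k=r_k$, since a nonconstant limit would be an additional bubble.

Consequently, given a small $\delta>0$ and any sufficiently large $L$, for large $k$ we have $|\sin u(t_k,r)|<\delta$ outside the windows $[\lambda_{j,k}/L,L\lambda_{j,k}]$. On each of the $N+1$ complementary intervals, $u(t_k)$ stays near a single multiple of $\pi$. This multiple is $0$ on the first interval and $n\pi$ on the last, and it changes by $\iota_j\pi$ across the $j$-th window. Hence $\sum\iota_j=n$ and $\norm{u(t_k)-\QQ_k}_{L^\infty}\to0$.

Next, $u(t,r)-u(t_k,r)\to0$ uniformly on $\{|t-t_k|\le r\}$. Otherwise, choose points $(t_k',r_k)$ where the difference stays away from zero. By \eqref{sup}, $r_k$ is bounded from below. The limit at scale $r_k$ then depends on time, contrary to Lemma~\ref{limit}. This proves \eqref{eta}.

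Finally, suppose that $t_k/\lambda_{N,k}$ is bounded along a subsequence. The limit at scale $\lambda_{N,k}$ is nonconstant and independent of time. But at the rescaled time $-t_k/\lambda_{N,k}$, the rescaled solution equals $u_0(\lambda_{N,k}r)$, which tends to $n\pi$. This contradiction shows that $\lambda_{N,k}\ll t_k$.
\end{proof}

\subsection{Convergence of the position in the energy norm}

\begin{Proposition}\label{pos}
Along the subsequence of Proposition~\ref{unif},
\begin{gather}
\norm{\Phi(t_k)-\QQ_k-u_L(t_k)}_H\longrightarrow0,\label{pos1}\\
\norm{u(t_k)-\QQ_k-u_L(t_k)}_H+\norm{(r^{-1}\sin u\;u_r)(t_k)}_{L^2}\longrightarrow0 .\label{pos2}
\end{gather}
\end{Proposition}

\begin{proof}
Write $Q_j=Q(\cdot/\lambda_{j,k})$ and $h_k=\Phi-\QQ_k-u_L$. Then $(h_k,\partial_th_k)(t_k)\in H\times L^2$. Since $\Box Q_j=r^{-2}F_0(Q_j)$, we have $\Box h_k=r^{-2}(f_1+f_2+f_3)$, where
\[
f_1=F_1(r,u)-F_0(u),\qquad f_2=F_0(u)-F_0(\QQ_k),\qquad f_3=F_0(\QQ_k)-\sum_j\iota_jF_0(Q_j).
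\]
We claim that $\sum_iM_i(f_l;t_k)\to0$ for $l=1,2,3$.

For $f_1$, note that $|(1+a^2)a^{-3}-2|\les\min(1,r^{-2})$. By \eqref{sup},
\[
|f_1|\les|u|^3\min(1,r^{-2})\les\min(r^{3/2},r^{-2}).
\]
For each fixed $i$, we have $M_i(u;t_k)\to0$, by \eqref{eta} and $\lambda_{1,k}\to\infty$. The claim follows by dominated convergence in $i$.

For $f_2$, take $k$ so large that $\eta_k\le\pi/2$. On $\{|t-t_k|\le r\}$ we then have
\[
|u-\QQ_k|\les|\sin(u-\QQ_k)|\le|\sin u|+\sum_j\sin Q_j .
\]
The right side therefore controls $|\sin y|$ for all $y$ between $u$ and $\QQ_k$. By \eqref{lip},
\[
|f_2|\les\eta_k\Big(\sin^2u+\sum_j\sin^2Q_j\Big).
\]
Lemma~\ref{max} and the formula $\sin Q(r)=2r/(1+r^2)$ give $\sum_iM_i(f_2;t_k)\les\eta_k$.

For $f_3$, put $z_j=\exp(2\sqrt{-1}\,\iota_jQ_j)-1$, so that $|z_j|=2\sin Q_j$. Then
\[
f_3=-\frac12\operatorname{Im}\Big(\prod_j(1+z_j)-1-\sum_jz_j\Big),\qquad\text{so}\qquad|f_3|\les\sum_{j<j'}\sin Q_j\,\sin Q_{j'} .
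\]
The dyadic sum of the term $(j,j')$ is $O\big((\lambda_{j,k}/\lambda_{j',k})\log(\lambda_{j',k}/\lambda_{j,k})\big)$, which tends to zero. The claim is proved, and \eqref{blocks} shows that $\Box h_k\to0$ in $L^1L^2(\Omega(t_k,0))$.

We now bound the asymptotic terms in Corollary~\ref{chan}. For fixed $k$, the norm $\norm{\QQ_k-n\pi}_{H_{>R}}$ tends to zero as $R\to\infty$. By \eqref{ext2} with $\sigma=t_k$,
\[
\lim_{t\to+\infty}\norm{h_k(t)}_{H_{>|t-t_k|}}=0 .
\]
For $t<0$ we have $|t-t_k|=t_k+|t|$. Hence \eqref{ext1} gives
\[
\limsup_{t\to-\infty}\norm{h_k(t)}_{H_{>|t-t_k|}}\le\sup_tD(t,t_k+|t|)\longrightarrow0\qquad\text{as }k\to\infty .
\]
Estimate \eqref{ch1} now yields \eqref{pos1}.

To prove \eqref{pos2}, fix $R\ge1$. Both $\QQ_k$ and $u_L(t_k)$ tend to zero in $H_{<R}$, and hence so does $\Phi(t_k)$. By \eqref{dPhi} and $|u|\le|\Phi|$, the functions $u/r$ and $au_r$ tend to zero in $L^2_{<R}$ at the times $t_k$. Since $a^2u_r^2=u_r^2+(r^{-1}\sin u\,u_r)^2$, the region $r<R$ contributes $o(1)$ to \eqref{pos2}. In the region $r>R$, \eqref{far} and the energy bound give
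\[
\norm{\Phi-u}_{H_{>R}}+\norm{r^{-1}\sin u\;u_r}_{L^2_{>R}}\les R^{-1}.
\]
Letting $k\to\infty$ and then $R\to\infty$ completes the proof.
\end{proof}

\subsection{Convergence of the velocity}

\begin{proof}[Proof of Theorem~\ref{main}]
Existence and uniqueness were shown in Proposition~\ref{gwp}. Let $\kappa(t)=\Phi_t(t)-\partial_tu_L(t)$.

\emph{Step 1. The norm of $\kappa$ has a limit.} Split the inner product $\langle\kappa,\partial_tu_L\rangle_{L^2}$ at $r=t-\sigma$. By \eqref{inner} and \eqref{ext2}, it tends to zero. Hence
\[
\tfrac12\norm{\Phi_t(t)}_{L^2}^2=\tfrac12\norm{\kappa(t)}_{L^2}^2+\tfrac12E_L+o(1).
\]
Now take a subsequence as in Proposition~\ref{unif}. We have $\norm{Q'}_{L^2}^2=\norm{r^{-1}\sin Q}_{L^2}^2=2$. The scales $\lambda_{j,k}$ are separated from each other and from $t_k$, so all cross terms vanish in the limit. By \eqref{pos2} and \eqref{fried}, at time $t_k$,
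\[
\tfrac12\norm{au_r}_{L^2}^2+\tfrac12\norm{r^{-1}\sin u}_{L^2}^2=2N+\tfrac12E_L+o(1).
\]
Adding these identities, we find
\begin{equation}\label{quant}
E=2N+E_L+\tfrac12\norm{\kappa(t_k)}_{L^2}^2+o(1).
\end{equation}
Thus every limit point of $\frac12\norm{\kappa(t)}_{L^2}^2$ as $t\to\infty$ lies in the discrete set $E-E_L-2\Z$. This function is bounded and continuous, so its set of limit points is connected. It therefore converges, and $N$ is the same for all sequences.

\emph{Step 2. The limit is zero.} For almost every $\sigma>0$, we may integrate \eqref{vir} over $\{0<r<t-\sigma,\ t<T\}$. There is no contribution from the origin, because the error from a cut-off at $r=\delta$ is bounded by $C\iint_{r<2\delta}e$. On the cone, $|p+e-2V|\le e+p$. Therefore
\begin{equation}\label{vir2}
\frac1T\int_\sigma^T\norm{u_t(t)}_{L^2_{<t-\sigma}}^2dt\le\frac1T\Big|\int_0^{T-\sigma}r\,p(T,r)\,dr\Big|+\int_\sigma^T\frac tT\,(e+p)(t,t-\sigma)\,dt .
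\end{equation}
The last term tends to zero as $T\to\infty$, by \eqref{flux} and dominated convergence.

Since $p=r\,\Phi_t\,au_r$, the first term on the right is at most $C\norm{(r/T)\,au_r(T)}_{L^2_{<T-\sigma}}$. Along any sequence $T\to\infty$, extract a subsequence and apply \eqref{pos2}, noting that $|a-1|\le r^{-1}|\sin u|$. The bubbles contribute $o(1)$ because $\lambda_{N,k}\ll T$. By \eqref{inner}, the free wave contributes at most $\gamma(\sigma)+o(1)$. So the upper limit of the left side of \eqref{vir2} is $O(\gamma(\sigma))$.

For $r\ge1$ we have $\Phi_t^2\le2u_t^2$, and it remains to control $\Phi_t$ for $r<1$. Let $\chi\ge0$ be a smooth cut-off equal to $1$ on $(0,1]$ and to $0$ on $[2,\infty)$. Test \eqref{semi} against $\chi\Phi$, and use $|F_1(r,u)|\le2|\Phi|$. This gives
\[
\frac{d}{dt}\int_0^\infty\chi\,\Phi\,\Phi_t\,r\,dr=\int_0^\infty\chi\,\Phi_t^2\,r\,dr+O\big(\norm{\Phi(t)}_{H_{<2}}^2\big).
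\]
By \eqref{pos1}, which holds along a subsequence of any sequence of times, $\norm{\Phi(t)}_{H_{<2}}\to0$ as $t\to\infty$. It follows that $T^{-1}\int_0^T\norm{\Phi_t}_{L^2_{<1}}^2dt\to0$.

Combining these bounds with \eqref{inner} and \eqref{ext2}, we obtain
\[
\lim_{t\to\infty}\norm{\kappa(t)}_{L^2}^2=\lim_{T\to\infty}\frac1T\int_0^T\norm{\kappa(t)}_{L^2}^2\,dt\les\gamma(\sigma)+\gamma(\sigma)^2 .
\]
Letting $\sigma\to\infty$ shows that $\kappa(t)\to0$ in $L^2$. In particular, $au_t\to0$ in $L^2_{<R}$ for every $R$. Splitting at $r=R$, as at the end of the proof of Proposition~\ref{pos}, we get
\begin{equation}\label{vel}
\norm{u_t(t)-\partial_tu_L(t)}_{L^2}+\norm{(r^{-1}\sin u\;u_t)(t)}_{L^2}\longrightarrow0 .
\end{equation}
Now \eqref{quartic} follows from \eqref{pos2}, \eqref{quant}, and \eqref{vel}.

\emph{Step 3. Choice of the parameters.} For $t>0$, set
\[
S(t,\lambda)=\int_0^\lambda\Big(\frac{\sin^2u(t,r)}{r}+\frac1{t(1+r)^2}\Big)\,dr .
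\]
This function is continuous, and strictly increasing in $\lambda$. Along any subsequence as in Proposition~\ref{unif}, estimates \eqref{pos2} and \eqref{fried} give
\[
S(t_k,\lambda)=\sum_{j=1}^N\frac{2\lambda^2}{\lambda^2+\lambda_{j,k}^2}+o(1),\qquad\text{uniformly in }\lambda>0.
\]
For large $t$, we may therefore define continuous functions $\lambda_j(t)$, $1\le j\le N$, by $S(t,\lambda_j(t))=2j-1$. They satisfy $\lambda_j(t_k)/\lambda_{j,k}\to1$ along every such subsequence, which proves \eqref{scales}.

The function $t\mapsto u(t,2\lambda_j(t))-u(t,\lambda_j(t))$ is continuous, and along every such subsequence it tends to $\iota_j(Q(2)-Q(1))$. It therefore has a constant sign for large $t$, so $\iota_j$ does not depend on the sequence. Since $\norm{Q(\cdot/\lambda)-Q}_H\to0$ as $\lambda\to1$, estimate \eqref{pos2} holds with the parameters $\iota_j$ and $\lambda_j(t_k)$ along a subsequence of every sequence $t_k\to\infty$. Together with \eqref{vel}, this proves \eqref{res}.
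\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Since $\sum\iota_j=n$, the integer $N-|n|$ is even and nonnegative. By \eqref{quartic}, $2N\le E<2|n|+4$. So $N=|n|$, and all the signs agree. The set of data is open because $E$ is continuous. It contains $0$ if $n=0$. If $n\neq0$, take $u_1=0$ and $u_0=\operatorname{sign}(n)\sum_{j=1}^{|n|}Q(\cdot/\lambda_j)$. The quartic part of the energy is $O(\lambda_1^{-2})$, so the energy tends to $2|n|$ as $\lambda_1$ and the ratios $\lambda_{j+1}/\lambda_j$ tend to infinity.
\end{proof}

\section{Rigidity method}\label{sec:rigid}

\begin{proof}[Proof of Proposition~\ref{rigid}]
Fix $\tau\in\R$. Let $\Phi=\varphi(r,U)$ and
\[
h(t,r)=\Phi(t+\tau,r)-\Phi(t,r).
\]
We will show that $h=0$ on $\{|t|\le r\}$. Taking $t=0$ then gives $U(\tau,\cdot)=U(0,\cdot)$ for every $\tau$. Constants in this proof may depend on $U$, $\varepsilon$, and $\tau$.

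\emph{Step 1. The equation for $h$.} Since $\Phi_t=aU_t$, conditions (i) and (ii) give
\begin{equation}\label{hb}
|h(t,r)|\les r^{-1},\qquad h(t)\in L^2\quad\text{for every }t .
\end{equation}
Thus the numbers $\nu_i=M_i(rh;0)$ form a bounded sequence. We have $\Box h=f$, where
\[
r^2f=F_\varepsilon(r,U(t+\tau,r))-F_\varepsilon(r,U(t,r)).
\]
Any $y$ between $U(t,r)$ and $U(t+\tau,r)$ satisfies $|\sin y|\le|\sin U(t,r)|+C/r$. By \eqref{lip},
\begin{equation}\label{fb}
r^2|f|\le2|h|,\qquad M_i(r^2f;0)\les2^{-i}c_i\nu_i,\qquad\text{where}\quad c_i=M_i(\sin U;0)^2+4^{-i}.
\end{equation}
By (iii), $\sum_{i\ge0}c_i<\infty$.

Let $R>0$ and $|t_0|\le R$. Then $\Omega(t_0,R)\subset\Omega(0,0)\cap\{r>R\}$, so $f\in L^1L^2(\Omega(t_0,R))$ by \eqref{blocks} and \eqref{fb}. The equation makes $(h,h_t)$ weakly continuous in time. Hence (i), \eqref{far}, and \eqref{hb} give $(h,h_t)(t_0)\in H_{>R}\times L^2_{>R}$. By uniqueness for the wave equation in one space variable, $h$ agrees in $\Omega(t_0,R)$ with the finite energy solution having these data and source $f$.

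Next, $h$ does not radiate. For $\rho>R$, the linear energy inequality gives
\[
\sup_t\norm{h(t)}_{H_{>\rho+|t-t_0|}}\les\norm{(h,h_t)(t_0)}_{H_{>\rho}\times L^2_{>\rho}}+\norm{f}_{L^1L^2(\Omega(t_0,\rho))},
\]
and the right side tends to zero as $\rho\to\infty$. On the remaining strip $R<r-|t-t_0|<\rho$, we have $|h_r|+|h|/r\les1/r$ for large $|t|$, by (ii) and \eqref{far}. The strip thus contributes $O(\rho/|t|)$ to the squared norm. It follows that $\norm{h(t)}_{H_{>R+|t-t_0|}}\to0$ as $t\to\pm\infty$. Now \eqref{ch2} gives
\begin{equation}\label{key}
|2R\,h(t_0,2R)-R\,h(t_0,R)|\les R\,\norm{f}_{L^1L^2(\Omega(t_0,R))}\qquad\text{whenever }|t_0|\le R,
\end{equation}
with an absolute constant.

\emph{Step 2. Vanishing for large $r$.} Let $I\ge0$, $2^I\le R\le2^{I+1}$, and $|t_0|\le R$. Apply \eqref{key} at the radii $2^lR$, $l\ge0$. By \eqref{blocks} and \eqref{fb},
\[
\sum_{l\ge0}\big|2^{l+1}R\,h(t_0,2^{l+1}R)-2^lR\,h(t_0,2^lR)\big|\les\sum_{l\ge0}2^{I+l}\sum_{i\ge I+l}2^{-i}c_i\nu_i\les\sum_{i\ge I}c_i\nu_i .
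\]
By \eqref{hb}, $\int_0^\infty(rh(t_0,r))^2\,dr/r<\infty$. So for each $t_0$ and almost every $R$, the sequence $2^lR\,h(t_0,2^lR)$ is square summable, and in particular tends to zero. Telescoping gives
\[
R\,|h(t_0,R)|\les\sum_{i\ge I}c_i\nu_i .
\]
By continuity of $h$, this holds on the whole block. Taking the supremum over $t_0$ and $R$, we arrive at
\[
\nu_I\le C\sum_{i\ge I}c_i\nu_i\qquad\text{for all }I\ge0,
\]
with $C$ independent of $I$. Choose $I_0$ so that $C\sum_{i\ge I_0}c_i\le1/2$. Since $(\nu_i)$ is bounded, we conclude that $\nu_i=0$ for all $i\ge I_0$.

\emph{Step 3. Propagation to the origin.} Let $\rho_*$ be the infimum of all $\rho>0$ such that $h=0$ on $\{r\ge\rho,\ |t|\le r\}$. It is finite by Step~2. Suppose that $\rho_*>0$. For $0<\delta\le\rho_*/2$, put
\[
\nu=\sup\{|h(t,r)|:\ \rho_*-\delta\le r\le\rho_*,\ |t|\le r\}.
\]
Take $R\in[\rho_*-\delta,\rho_*]$ and $|t_0|\le R$. Then $h(t_0,2R)=0$. Within $\Omega(t_0,R)$, the source $f$ is supported in $\{R\le r\le\rho_*,\ |t-t_0|\le\delta\}$, where $|f|\le8\nu/\rho_*^2$ by \eqref{fb}. Thus \eqref{key} gives
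\[
|h(t_0,R)|\les(\delta/\rho_*)^{3/2}\,\nu .
\]
Taking the supremum over $t_0$ and $R$, we find that $\nu=0$ for small $\delta$. This contradicts the definition of $\rho_*$. Hence $\rho_*=0$, and the proof is complete.
\end{proof}

\end{document}
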